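# Strongly regular graphs have quasipolynomially many automorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a strongly regular graph on $v$ vertices has at most $v^{O(\log v)}$ automorphisms, unless it or its complement is a disjoint union of cliques, a triangular graph or a lattice graph. This proves a conjecture of Babai. The symplectic graphs show that the bound is sharp up to the constant in the exponent. The best previous bound was $\exp(\widetilde O(v^{9/37}))$. We also improve the claw bound: a primitive strongly regular graph with integral least eigenvalue $-m$ has $\lambda=O(\mu+m^3)$, unless it is a Steiner graph or a Latin square graph.

## 1. Introduction

The constructions of Wallis, Fon-Der-Flaass, Muzychuk and Kabanov produce hyperexponentially many strongly regular graphs with the parameters of classical ones. For example, the decompositions studied by Gavrilyuk and Kabanov [GK] give that many graphs with the parameters of the complement of the symplectic graph $\mathsf{Sp}(2d,q)$. One may ask whether such freedom can produce graphs that are far more symmetric than the classical ones. We show that no construction can.

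Following Babai, call a strongly regular graph *trivial* if it or its complement is a disjoint union of cliques. The non-trivial graphs are thus the primitive ones. Call it *graphic* if it or its complement is the line graph of $K_n$ or $K_{n,n}$. Trivial and graphic graphs have $\exp(\Omega(\sqrt v))$ automorphisms.

**Conjecture** (Babai [B3]). *There is a constant $C$ such that every non-trivial, non-graphic strongly regular graph on $v$ vertices has at most $\exp((\log v)^C)$ automorphisms.*

### Previous results

The known general upper bounds on the number of automorphisms are:

- $\exp(\widetilde O(v^{1/2}))$, by Babai [B1];
- $\exp(\widetilde O(v^{1/3}))$, by Spielman [Sp];
- $\exp(\widetilde O(v^{9/37}))$, by Chen, Sun and Teng (see [Su] and [Ki, §1.3]).

Here $\widetilde O$ hides powers of $\log v$. The conjecture was known when the automorphism group is primitive [B3]. Bounds of the conjectured form were known for Latin squares [Mi] and Steiner designs [BW, CST].

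Pyber and Skresanov [PS] proved an analogue for distance-regular graphs under transitivity assumptions, and record the conjecture as open. The analogous conjecture for primitive coherent configurations is false [Eb].

### New results

A *base* of a permutation group is a set of points whose pointwise stabiliser is trivial. A group of degree $v$ with a base of size $b$ has order at most $v^b$. Logarithms are to base 2, and all implied constants are absolute.

**Theorem 1.** *Let $\Gamma$ be a non-trivial, non-graphic strongly regular graph on $v$ vertices. Then:*

*(a) every nilpotent subgroup of $\operatorname{Aut}\Gamma$ has a base of size $O(\log v)$;*

*(b) $|\operatorname{Aut}\Gamma|\le v^{O(\log v)}$;*

*(c) $\operatorname{Aut}\Gamma$ has a base of size $O(\log v\,\log\log v)$.*

Parts (a) and (b) are sharp. The graph $\mathsf{Sp}(2d,2)$ has $v=4^d-1$ vertices and at least $2^{2d^2}\ge v^{(\log v)/2}$ automorphisms, including a subgroup of order $2^{d^2}$.

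The proof needs a new restriction on the parameters.

**Theorem 2.** *Let $\Gamma$ be a primitive strongly regular graph with parameters $(v,k,\lambda,\mu)$ and integral eigenvalues $k>r>-m$. If $\Gamma$ is neither a Steiner graph nor a Latin square graph, then*
$$r\le 300(\mu+m^3).$$
*Consequently $\lambda=O(\mu+m^3)=O(m^4)$ and $v=O(m^6)$.*

Neumaier's claw bound [Ne] is $r=O(m^2\mu)$. Koolen, Lv, Markowsky and Park [KLMP], extending work of Metsch, improved it to $r=O(m\mu)$. That gives $\lambda=O(m^5)$ and $v=O(m^8)$. Theorem 2 is stronger once $\mu$ exceeds a constant multiple of $m^2$.

Theorem 1(a) and Theorem 2 do not use the classification of finite simple groups. Neither does the bound in Theorem 1(b) for solvable subgroups. The classification enters only in Section 6, where we pass to the full group.

### Method

To a nilpotent group $H$ of automorphisms we attach a potential of size $O(\log v)$. One part records the orbit lengths. The other records how the $r$-eigenspace decomposes into irreducible $H$-modules. We show that if $H\ne1$, then fixing a random vertex raises the potential by an absolute constant on average.

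The second part of the potential is inspired by the lower bounds for two-query locally decodable codes [GKST, KW]. No result about codes is used.

## 2. Preliminaries and two easy cases

Throughout, $\Gamma$ is a primitive strongly regular graph with vertex set $V$, parameters $(v,k,\lambda,\mu)$, adjacency matrix $A$ and eigenvalues $k>r>-m$. We write $\Gamma(x)$ for the neighbourhood of $x$ and $J$ for the all-ones matrix, and we put $\delta=k/v$. We use the standard identities [BV]
$$k-\mu=rm,\qquad \lambda-\mu=r-m,\qquad \mu v=(k-r)(k+m),\qquad \mu(v-k-1)=k(k-\lambda-1).$$
Unless $\Gamma$ is a conference graph, in which case $k=(v-1)/2$, the eigenvalues are integers. For integral eigenvalues we have $r\ge1$ and $m\ge2$.

A *Steiner graph* is the block graph of a Steiner 2-design with blocks of size $m$. A *Latin square graph* is the point graph of a net with $m$ parallel classes. We quote three results.

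**Fact A** ([KLMP]). *If $m$ is an integer and $\lambda>\frac83m(\mu-1)-\frac23\mu+3m-\frac{10}3$, then $\Gamma$ is a Steiner graph or a Latin square graph.*

The right-hand side is less than $3m\mu$. So the conclusion holds whenever $r>4m\mu$.

**Fact B** ([Ne, Theorem 3.1]). *If $m$ is an integer, then $\mu\le m^3(2m-3)$.*

**Fact C** ([BW, CST]). *The automorphism group of a Steiner 2-design on $n$ points, with block size at least 3 and less than $n$, has a base of $O(\log n)$ points.*

The next two lemmas are known. We include the short proofs.

**Lemma 3** (Babai [B1]). *If $k\le(v-1)/2$, then $\operatorname{Aut}\Gamma$ has a base of size $O(\delta^{-1}\log v)$.*

*Proof.* The metric $|\Gamma(x)\triangle\Gamma(y)|$ equals $2(k-\lambda)$ on adjacent pairs and $2(k-\mu)$ on distinct non-adjacent pairs. Both $\Gamma$ and its complement have diameter 2, so each of these two values is at most twice the other. Also $\mu\le k-\lambda$, because $v-k-1\ge k$. Hence
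$$k\le(k-\lambda)+(k-\mu)\le3\min(k-\lambda,\,k-\mu).$$
So $|\Gamma(x)\triangle\Gamma(y)|\ge2k/3$ for all $x\ne y$. With positive probability, a random set of $O(\delta^{-1}\log v)$ vertices meets all these sets. Such a set is a base. ∎

**Lemma 4.** *If $\Gamma$ is non-graphic, has integral eigenvalues and satisfies $r>4m\mu$, then $\operatorname{Aut}\Gamma$ has a base of size $O(\log v)$.*

*Proof.* By Fact A, $\Gamma$ is a Steiner graph or a Latin square graph. Since it is non-graphic, $m\ge3$. In both cases $\Gamma$ is the point graph of a partial geometry. The lines have size $1+k/m$, and a vertex off a line has $\mu/m$ neighbours on it.

Let $C$ be a clique not contained in a line, and let $L$ be a line through two of its vertices. Then $|C\cap L|\le\mu/m$ and $|C\setminus L|\le\lambda+2-|L|$. Thus $|C|\le\mu-m+1<|L|$. So the lines are exactly the largest cliques, and $\operatorname{Aut}\Gamma$ preserves the geometry.

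In the Steiner case apply Fact C. Each point of the design can be fixed by fixing two blocks through it.

In the Latin square case we follow Miller [Mi]. Fix a vertex $o$ and three of its neighbours, on three different lines through $o$. The stabiliser preserves the three corresponding parallel classes. It therefore acts faithfully, by automorphisms, on the coordinate loop of this 3-net with origin $o$. The elements of this loop are the vertices on one line through $o$. A proper subloop of a finite loop has at most half its order, so the loop has $O(\log v)$ generators. Fixing these gives a base. ∎

## 3. A new bound on the second eigenvalue

The next proof uses positivity to bound the number of 4-cliques from below, as Bondarenko, Prymak and Radchenko did with spherical harmonics [BPR]. It ends with a clique argument of Bruck–Bose type.

**Lemma 5.** *If the eigenvalues are integers and $r>300(\mu+m^3)$, then $\mu\le8m^2$. In particular $r>4m\mu$.*

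*Proof.* Put
$$c=\frac{k-r}{v}=\frac{\mu}{k+m},\qquad F=rI-A+cJ,\qquad K=A+mI.$$
Then $0<c<1$, and $F$ is $r+m$ times the orthogonal projection onto the $(-m)$-eigenspace. The entrywise square of $K$ is $K_2=A+m^2I$, and $FK_2=(m^2-m)F$.

*A positivity inequality.* The matrix $K$ is positive semidefinite, so it is the Gram matrix of real vectors $p_x$, $x\in V$. Define
$$\Psi_1=\sum_{x,y}F_{xy}\,p_x\otimes p_x\otimes p_y\otimes p_y.$$
Define $\Psi_2$ and $\Psi_3$ in the same way, with the tensor factors in the orders $xyxy$ and $xyyx$. All three have squared norm
$$N=\operatorname{tr}(FK_2FK_2)=(m^2-m)^2(r+m)\,v\,(r+c)\le2m^4(r+m)vr.$$
Any two of them have inner product
$$\tau=\sum_{x,y,z,w}F_{xy}F_{zw}K_{xz}K_{xw}K_{yz}K_{yw}=\sum_{x,y}F_{xy}\,q(x,y),$$
where $q(x,y)=h_{xy}^{\mathsf T}Fh_{xy}$ and $h_{xy}(z)=K_{xz}K_{yz}$. From $\|\Psi_1+\Psi_2+\Psi_3\|^2\ge0$ we get $\tau\ge-N/2$.

We split the sum for $\tau$ into three parts.

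- The terms with $x=y$ contribute $(r+c)\operatorname{tr}(K_2FK_2)=(m^2-m)^2v(r+c)^2\le N$.
- If $x,y$ are distinct and non-adjacent, then $h_{xy}$ is the indicator vector of a set of size $\mu$. Hence $q(x,y)\le(r+m)\mu$. The rows of $F$ sum to zero, so $c(v-k-1)\le k(1-c)$. These terms therefore contribute at most $vk(1-c)(r+m)\mu$.
- Adjacent pairs contribute $-vk(1-c)\bar q$, where $\bar q$ is the mean of $q$ over the edges.

Since $k(1-c)\ge k-\mu=rm$, we obtain
$$\bar q\le(r+m)\mu+\frac{3N}{2vrm}\le(r+m)(\mu+3m^3).\tag{1}$$

*Most edges lie in large cliques.* For an edge $xy$ let $\Lambda=\Gamma(x)\cap\Gamma(y)$. Let $n(x,y)$ be the number of ordered pairs of distinct non-adjacent vertices in $\Lambda$. We have $h_{xy}=m(e_x+e_y)+\mathbf 1_\Lambda$, where $e_x$ is a standard basis vector. Dropping the term $cJ$ of $F$ gives
$$q(x,y)\ge r(2m^2+\lambda)-\bigl(2m^2+4m\lambda+\lambda(\lambda-1)-n(x,y)\bigr)\ge n(x,y)-\lambda(\mu+3m).$$
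The hypothesis implies $0.99r\le\lambda\le1.01r$, $\ r+m\le1.01r$ and $k\le1.01rm$. By (1), the mean of $n(x,y)$ over the edges is at most
$$(r+m)(\mu+3m^3)+\lambda(\mu+3m)\le4.04\,r(\mu+m^3)<\lambda^2/64.$$
So at least three quarters of the edges have $n(x,y)\le\lambda^2/16$.

For such an edge, at least $3\lambda/4$ vertices of $\Lambda$ are non-adjacent to at most $\lambda/4$ other vertices of $\Lambda$. Any two of them have at least $\lambda/2-2>\mu$ common neighbours, so they are adjacent. The edge therefore lies in a maximal clique of size at least $3\lambda/4+2$. Call such maximal cliques *large*.

*Counting paths.* Two distinct maximal cliques share at most $\mu$ vertices, because their union contains a non-adjacent pair. If two distinct large cliques shared an edge, their union would have at most $\lambda+2$ vertices and at least $3\lambda/2+4-\mu$ vertices. This is impossible. Hence distinct large cliques share at most one vertex, and each vertex lies in at most $k/(3\lambda/4)\le2m$ of them.

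Choose an induced path $x\sim y\sim z$ uniformly at random. Each of its two edges is uniformly distributed, so with probability at least $1/2$ both lie in large cliques. Given $x$ and $z$, this happens for at most $(2m)^2$ of the $\mu$ choices of $y$. Thus $\mu\le8m^2$, and $r>300m^3>4m\mu$. ∎

*Proof of Theorem 2.* Fact A gives $r\le4m\mu$. Lemma 5 then gives $r\le300(\mu+m^3)$. The bounds on $\lambda=\mu+r-m$ follow, using Fact B.

Finally, $v\le2k^2/\mu$ and $k=rm+\mu$. If $\mu\le m^2$, then $k\le5m^2\mu$, so $v\le50m^6$. If $m^2<\mu\le2m^4$, then $k=O(m\mu+m^4)$, so $v=O(m^2\mu+m^8/\mu)=O(m^6)$. ∎

## 4. A potential on representations

Every subgroup $H'$ of a finite nilpotent group $H$ is subnormal. Induction along a subnormal series gives two divisibility facts.

- **(D1)** The length of an $H'$-orbit divides the length of the $H$-orbit containing it.
- **(D2)** The degree of an irreducible constituent of the restriction to $H'$ of an irreducible complex $H$-module divides the degree of that module. This uses Clifford's theorem.

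Let $W$ be a unitary representation of $H$ of dimension $f$. Write $W\cong\bigoplus_i U_i^{\oplus n_i}$, where $n_i\ge1$ and the $U_i$ are pairwise non-isomorphic irreducible modules of degrees $d_i$. Define
$$\Theta(H)=\sum_i\frac{n_id_i}{f}\log\frac{n_i}{d_i}.$$
Then $|\Theta(H)|\le\log f$. For $H'\le H$, define $\Theta(H')$ using the restriction of $W$.

**Lemma 6.** *Let $H$ be nilpotent and $H'\le H$. There is an orthogonal projection $Q$ on $W$, commuting with $H$, such that:*

*(i) $\Theta(H')-\Theta(H)\ge(\operatorname{rank}Q)/f$;*

*(ii) every $H'$-invariant subspace of $\ker Q$ is $H$-invariant.*

*Proof.* Write $U_i|_{H'}\cong\bigoplus_j(U'_j)^{\oplus c_{ij}}$, where the $U'_j$ are distinct irreducible $H'$-modules of degrees $d'_j$. The multiplicity of $U'_j$ in $W$ is $n'_j=\sum_in_ic_{ij}$. Hence
$$\Theta(H')-\Theta(H)=\sum_{i,j:\,c_{ij}>0}\frac{n_ic_{ij}d'_j}{f}\left(\log\frac{n'_j}{n_i}+\log\frac{d_i}{d'_j}\right).\tag{2}$$
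Both logarithms are non-negative.

Call $i$ *stable* if $U_i|_{H'}$ is irreducible, say isomorphic to $U'_j$, and $n_i>n'_j/2$. Let $Q$ be the projection onto the sum of the $H$-isotypic components with unstable index.

Suppose $i$ is unstable. If $U_i|_{H'}$ is reducible, then $d_i\ge2d'_j$ for each constituent, by (D2). If it is irreducible, then $n'_j\ge2n_i$. In either case the terms of (2) with this $i$ sum to at least $n_id_i/f$. This proves (i).

The stable $U_i$ restrict to irreducible $H'$-modules, and these are pairwise non-isomorphic because $n_i>n'_j/2$. By Wedderburn's theorem, the group algebra $\mathbb CH'$ maps onto $\bigoplus_{i\text{ stable}}\operatorname{End}(U_i)$. So each element of $H$ acts on $\ker Q$ as some element of $\mathbb CH'$ does. This proves (ii). ∎

## 5. Nilpotent groups acting on sparse graphs

In this section $\eta>0$ is a sufficiently small absolute constant. Implied constants do not depend on $\eta$. We assume
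$$\delta\le\eta\qquad\text{and}\qquad r\le4m\mu.\tag{3}$$
In particular $\Gamma$ is not a conference graph, so its eigenvalues are integers.

### 5.1. Parameter estimates

Put $\varepsilon=\max(\lambda,\mu)/k$. Then
$$\mu\le2\delta k,\qquad k\le2rm,\qquad m^{-2}\le10\delta,\qquad \varepsilon\le4\sqrt\delta,\qquad r\le300(\mu+m^3).\tag{4}$$
The first inequality follows from $\mu(v-k-1)\le k^2$. The second then follows from $k=rm+\mu$. For the third, $k=rm+\mu\le5m^2\mu\le10m^2\delta k$. For the fourth, $\varepsilon\le(\mu+r)/k\le2\delta+1/m$. The fifth follows from Lemma 5.

**Lemma 7** (Babai's argument [B2]). *A non-identity automorphism $g$ fixes at most $2\varepsilon v$ vertices.*

*Proof.* Let $S$ be the set of fixed vertices. The neighbours in $S$ of a vertex $x\notin S$ are common neighbours of $x$ and $x^g$, so there are at most $\varepsilon k$ of them. The standard eigenvalue bound gives at least $(k-r)|S|(v-|S|)/v$ edges leaving $S$. Hence $|S|/v\le\varepsilon k/(k-r)\le2\varepsilon$. ∎

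### 5.2. The eigenspace

Let $W\le\mathbb C^V$ be the $r$-eigenspace, $f$ its dimension and $E$ the orthogonal projection onto it. Then
$$E=\frac{A+mI-tJ}{r+m},\qquad t=\frac{k+m}{v}\le\frac12.$$
The unit vectors $u_y=\sqrt{v/f}\,Ee_y$ are permuted by $\operatorname{Aut}\Gamma$ as the vertices are. Their Gram matrix is $\mathcal G=(A+mI-tJ)/(m-t)$.

Write $\preceq$ for the positive semidefinite order. Since $A+mI\succeq0$, we have
$$\mathcal G\preceq2(I+A/m),\qquad |\langle u_y,u_{y'}\rangle|\le\frac1m\quad(y\ne y'),\qquad \frac1v\sum_yu_yu_y^*=\frac{I_W}{f}.\tag{5}$$
Also $fr^2\le\operatorname{tr}A^2=vk$, so
$$(r/k)^2f\le1/\delta.\tag{6}$$

### 5.3. The main estimate

Unless stated otherwise, expectations are over uniformly random vertices. For nilpotent $H\le\operatorname{Aut}\Gamma$ put
$$\Phi(H)=\Theta(H)-\mathbb E_x\log|x^H|,$$
where $\Theta$ is computed on $W$. Then $-2\log v\le\Phi(H)\le\log v$.

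**Proposition 8.** *If $H\le\operatorname{Aut}\Gamma$ is nilpotent and $H\ne1$, then $\mathbb E_z\Phi(H_z)>\Phi(H)+\eta$.*

*Proof.* Suppose not. Call a pair $(x,z)$ *independent* if $H$ is transitive on $x^H\times z^H$, or equivalently if $x^{H_z}=x^H$. Call it *dependent* otherwise. By (D1), a dependent pair has $|x^{H_z}|\le|x^H|/2$.

Let $Q_z$ be the projection given by Lemma 6 for $H_z\le H$. Neither part of $\Phi$ decreases on passing to a subgroup, so
$$\Pr_{x,z}[(x,z)\text{ is dependent}]\le\eta,\qquad\mathbb E_z\operatorname{rank}Q_z\le\eta f.\tag{7}$$
We will show that $\|Q_zu_y\|$ is close to 1 for most edges $yz$, and that this contradicts the second inequality in (7).

For a vertex $y$ we use the following notation:
$$Y=y^H,\qquad M=|Y|,\qquad a=|\Gamma(y)\cap Y|,\qquad\rho(z)=|\Gamma(z)\cap Y|,$$
$$\bar\rho=\mathbb E_{z\in\Gamma(y)}\rho(z)=\frac1k\sum_{y'\in Y}|\Gamma(y)\cap\Gamma(y')|=\frac{k+a\lambda+(M-1-a)\mu}{k}.\tag{8}$$
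Let $\beta$ be the proportion of vertices $z$ with $\rho(z)>0$. All these quantities depend on $y$ only through $Y$.

**Step 1. Most vertices lie in long orbits.**

Choose $y$ uniformly, and then choose two neighbours $x,z$ of $y$ uniformly and independently. The probability that $x$ and $z$ are equal or adjacent is $(1+\lambda)/k\le2\varepsilon$. Every other ordered pair has probability $\mu/(vk^2)\le2/v^2$. By (7), the pair $(x,z)$ is dependent with probability at most $2\eta+2\varepsilon$.

Suppose that $(x,z)$ is an independent pair, and put $X=x^H$ and $Z=z^H$. All pairs in $X\times Z$ have the same number of common neighbours in $Y$. Each vertex of $Y$ has $|X|\rho(x)/M$ neighbours in $X$ and $|Z|\rho(z)/M$ neighbours in $Z$. By double counting, this common number is $\rho(x)\rho(z)/M$. It is at least 1, because $y$ is a common neighbour. Hence $\rho(x)\rho(z)\ge M$.

Now condition on a vertex $y$ with $1<M\le1/(4\varepsilon^2)$. By (8), $\bar\rho\le1+\varepsilon(M-1)$. Markov's inequality for the non-negative variable $\rho(x)\rho(z)-1$ gives
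$$\Pr[(x,z)\text{ is an independent pair}\mid y]\le\frac{\bar\rho^{\,2}-1}{M-1}\le2\varepsilon+\varepsilon^2(M-1)\le\frac12.$$
So such vertices $y$ make up a proportion at most $4\eta+4\varepsilon$ of $V$. By Lemma 7, the vertices with $M=1$ make up a proportion at most $2\varepsilon$. By (4), all remaining vertices have $M\ge1/(64\delta)$.

**Step 2. The structure of a typical orbit.**

If $z$ has a neighbour in $Y$ but is not adjacent to $y$, then $(y,z)$ is dependent. Hence $\mathbb E_y\beta\le\eta+\delta\le2\eta$. Call $y$ *good* if
$$M\ge\frac1{64\delta}\qquad\text{and}\qquad\beta\le\sqrt\eta.$$
The set of good vertices is $H$-invariant. By Step 1 and Markov's inequality, it has density $1-O(\sqrt\eta)$. In particular it is non-empty.

Let $y$ be good. We have $\sum_z\rho(z)=Mk$ and $\sum_z\rho(z)^2=Mk\bar\rho$. Cauchy–Schwarz on the support of $\rho$ gives
$$\delta M\le\beta\bar\rho\le\sqrt\eta\,\bar\rho.\tag{9}$$
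By (8), (4) and (9),
$$\bar\rho\le1+\frac{M\mu}{k}+\frac{a(r-m)}k\le66\,\delta M+\frac{a(r-m)}k\le\frac{\bar\rho}2+\frac{a(r-m)}k.$$
Since $\bar\rho\ge1$ and $rm\le k$, it follows that
$$r>m,\qquad a\ge1,\qquad\bar\rho\le2a/m.\tag{10}$$

As $a\le M$, (9) and (10) give $\delta m\le2\sqrt\eta$. Then (4) gives $\mu\le4\delta mr\le8\sqrt\eta\,r$. Substituting this into $r\le300(\mu+m^3)$ gives $r\le600m^3$. Therefore
$$\mu/m^3=O(\sqrt\eta).\tag{11}$$

**Step 3. Every good vertex $y$ satisfies**
$$\mathbb E_{z\in\Gamma(y)}\|Q_zu_y\|^2\ge1-O(\eta^{1/4}).\tag{12}$$

Let $A_Y$ be the adjacency matrix of the $a$-regular graph induced on $Y$. Put $D=A_Y-A_Y^2/a$. Its rows sum to zero, and its entries are as follows.

- Diagonal entries equal $-1$.
- Entries at adjacent pairs lie in $[0,1]$.
- All other entries lie in $[-\min(1,\mu/a),\,0]$.

The absolute values in a row thus sum to at most $2(1+\mu M/a)\le4\mu M/a$, and each is at most 1. So the Frobenius norm satisfies $\|D\|_F^2\le4\mu M^2/a$.

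The matrix $A_Y^2/a$ is positive semidefinite with trace $M$. Hence every orthogonal projection $\Pi$ on $\mathbb C^Y$ of rank at most $s$ satisfies
$$\operatorname{tr}(\Pi A_Y)\le M+\sqrt s\,\|D\|_F\le M+2M\sqrt{s\mu/a}.\tag{13}$$

Fix $z\in\Gamma(y)$ and put $P=I_W-Q_z$. The $H_z$-orbit of $y$ lies in $\Gamma(z)\cap Y$. So the $H_z$-module generated by $Pu_y$ has dimension at most $\rho(z)$. This module lies in $\ker Q_z$, so by Lemma 6(ii) it is $H$-invariant. It therefore contains $Pu_{y'}$ for every $y'\in Y$. These vectors all have the same norm, because $P$ commutes with $H$.

Their Gram matrix $B$ thus has rank at most $\rho(z)$ and trace $M\|Pu_y\|^2$. Projecting vectors can only decrease their Gram matrix in the order $\preceq$, so $B\preceq2(I+A_Y/m)$ by (5).

Let $\Pi$ be the projection onto the range of $B$. Then $\operatorname{tr}B=\operatorname{tr}(\Pi B)\le2\operatorname{tr}\bigl(\Pi(I+A_Y/m)\bigr)$, and (13) gives
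$$\|Pu_y\|^2\le\frac{2\rho(z)}M+\frac2m+\frac4m\sqrt{\frac{\rho(z)\mu}a}.$$
Average over $z\in\Gamma(y)$, using concavity of the square root and (10):
$$\mathbb E_{z\in\Gamma(y)}\|(I_W-Q_z)u_y\|^2\le\frac6m+4\sqrt{\frac{2\mu}{m^3}}.$$
By (4) and (11), the right-hand side is $O(\eta^{1/4})$. This proves (12).

**Step 4. Mixing.**

Define operators on $W$ by
$$\sigma_y=\frac1M\sum_{y'\in Y}u_{y'}u_{y'}^*\quad\text{if $y$ is good},\qquad\sigma_y=0\quad\text{otherwise}.$$
Since $Q_z$ commutes with $H$, we have $\operatorname{tr}(Q_z\sigma_y)=\|Q_zu_y\|^2$ for good $y$. By Steps 2 and 3,
$$\Sigma:=\mathbb E_y\,\mathbb E_{z\in\Gamma(y)}\operatorname{tr}(Q_z\sigma_y)\ge1-O(\eta^{1/4}).\tag{14}$$

The good vertices form a union of orbits, so (5) gives $\mathbb E_y\sigma_y\preceq I_W/f$. For good $y$, (4) and (5) give
$$\|\sigma_y\|_F^2=\frac1{M^2}\sum_{y',y''\in Y}|\langle u_{y'},u_{y''}\rangle|^2\le\frac1M+\frac1{m^2}\le74\,\delta.$$
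By (7), $\mathbb E_z\|Q_z\|_F^2=\mathbb E_z\operatorname{tr}Q_z\le\eta f$.

Since $r>m$, the operator $A/k$ has norm $r/k$ on functions of mean zero. The same holds, coordinate by coordinate, for functions with values in the Hilbert space of Hermitian operators on $W$. Apply this to $z\mapsto Q_z$ and $y\mapsto\sigma_y$, after subtracting their means:
$$\Sigma\le\operatorname{tr}\bigl((\mathbb E_zQ_z)(\mathbb E_y\sigma_y)\bigr)+\frac rk\bigl(\mathbb E_z\|Q_z\|_F^2\bigr)^{1/2}\bigl(\mathbb E_y\|\sigma_y\|_F^2\bigr)^{1/2}\le\eta+\frac rk\sqrt{74\,\eta f\delta}.$$
By (6), $\Sigma\le\eta+\sqrt{74\eta}$. For small $\eta$ this contradicts (14). ∎

From now on $\eta$ is fixed so that Proposition 8 holds and $8\sqrt\eta\le1/2$.

**Corollary 9.** *Under (3), every nilpotent $H\le\operatorname{Aut}\Gamma$ has a base of size at most $3\eta^{-1}\log v$.*

*Proof.* While the current group is non-trivial, Proposition 8 provides a vertex whose stabiliser has potential larger by more than $\eta$. The potential stays in an interval of length $3\log v$. ∎

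## 6. From nilpotent subgroups to the full group

We use three standard results. The last two depend on the classification of finite simple groups.

**Fact D.** *A finite solvable group $S$ satisfies $|S|\le|\mathrm{Fit}(S)|^{13/4}$, where $\mathrm{Fit}(S)$ is its Fitting subgroup.* This is the Pálfy–Wolf bound [Pa, Wo], applied to the faithful, completely reducible action of $S/\mathrm{Fit}(S)$ on $\mathrm{Fit}(S)/\mathrm{Frat}(S)$.

**Fact E** (Pyber; see [GPRV, Theorem 1.3]). *A primitive permutation group of degree $n$ has composition length $O(\log n)$.*

**Fact F.** *Every non-abelian finite simple group $T$ is generated by two elements* [AG]*, so $|\operatorname{Aut}T|\le|T|^2$. If $T$ is not alternating, it has a Sylow subgroup $P$ with $|T|\le|P|^{O(1)}$.* For groups of Lie type, the second statement follows from the order formulas by taking the defining characteristic. Only finitely many other groups remain.

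In the next two statements, $G$ is a permutation group of degree $v\ge5$ in which every non-identity element moves at least $v/2$ points.

**Lemma 10.** *Let $L\le G$ have a solvable normal subgroup $R$ with $L/R=T_1\times\dots\times T_\ell$, where the $T_i$ are non-abelian simple groups. Then $\ell=O(\log v)$.*

*Proof.* Let $X_i$ be the last term of the derived series of the preimage of $T_i$ in $L$. It is a non-trivial perfect normal subgroup of $L$. Each $X_i$ moves at least $v/2$ points, so some point $x$ is moved by at least $\ell/2$ of the $X_i$.

Choose a chain $L=L_0>L_1>\dots>L_s=L_x$ in which each subgroup is maximal in the previous one. Put
$$I_j=\{i:X_i\le L_{j-1},\ X_i\not\le L_j\}.$$
Then $\sum_j|I_j|\ge\ell/2$.

Fix $j$, and use bars for images in the primitive group induced by $L_{j-1}$ on the cosets of $L_j$. For $i\in I_j$, the group $\overline{X_i}$ is non-trivial, perfect and normal. Let $Z$ be the product of the $X_{i'}$ with $i'\in I_j\setminus\{i\}$. Then $[X_i,Z]\le R$ is solvable. If $\overline{X_i}\le\overline Z$, then
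$$\overline{X_i}=[\overline{X_i},\overline{X_i}]\le\overline{[X_i,Z]}$$
would be solvable, which is a contradiction.

So the successive products of the $\overline{X_i}$, $i\in I_j$, form a strictly increasing chain of normal subgroups. By Fact E, $|I_j|=O(\log|L_{j-1}:L_j|)$. Summing over $j$ gives $\ell=O(\log|L:L_x|)=O(\log v)$. ∎

**Proposition 11.** *Let $\nu(G)$ be the largest order of a nilpotent subgroup of $G$. There is an absolute constant $C_0\ge1$ such that*
$$\log|G|\le C_0\bigl(\log\nu(G)+\log v\,\log\log v\bigr).$$

*Proof.* By Fact D, every solvable subgroup of $G$ has order at most $\nu(G)^4$. This applies to the solvable radical $R$, so we may assume $G\ne R$.

The socle of $G/R$ is a product $T_1\times\dots\times T_\ell$ of non-abelian simple groups, and $G/R$ acts faithfully on it by conjugation. By Fact F,
$$|G|\le|R|\cdot\ell!\cdot\prod_i|T_i|^2.$$
Lemma 10 gives $\ell=O(\log v)$, so $\log\ell!=O(\log v\log\log v)$.

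For each non-alternating $T_i$, choose a Sylow subgroup $P_i$ as in Fact F. The preimage of $\prod P_i$ in $G$ is solvable. So the product of the orders of these $T_i$ is at most $\nu(G)^{O(1)}$.

An alternating factor $T_i\cong\mathrm{Alt}(t_i)$ contains a direct product of $\lfloor t_i/5\rfloor\ge t_i/10$ copies of $\mathrm{Alt}(5)$. Apply Lemma 10 to the preimage in $G$ of the product of all these copies. This gives $\sum t_i=O(\log v)$. So the product of the orders of the alternating factors is at most $(\sum t_i)!\le2^{O(\log v\log\log v)}$. ∎

## 7. Proof of Theorem 1

Passing to the complement if necessary, assume $k\le(v-1)/2$. If $\delta>\eta$, Lemma 3 gives a base of size $O(\log v)$ for $\operatorname{Aut}\Gamma$. If $\delta\le\eta$ and $r>4m\mu$, Lemma 4 does the same. In both cases (a), (b) and (c) follow.

We may therefore assume (3). Part (a) is then Corollary 9.

By Lemma 7, every non-identity automorphism moves at least $v/2$ vertices. So Proposition 11 applies to every subgroup of $\operatorname{Aut}\Gamma$. By (a), $\log\nu(\operatorname{Aut}\Gamma)=O(\log^2v)$. Hence $\log|\operatorname{Aut}\Gamma|=O(\log^2v)$, which is (b).

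For (c), start with $G=\operatorname{Aut}\Gamma$. While $\log|G|\ge2C_0\log v\log\log v$, Proposition 11 provides a nilpotent subgroup $H\le G$ with $\log|H|\ge(\log|G|)/(2C_0)$. Replace $G$ by the pointwise stabiliser in $G$ of a base of $H$ of size $O(\log v)$. This stabiliser meets $H$ trivially, so its order is at most $|G|/|H|$.

Each round thus multiplies $\log|G|$ by at most $1-1/(2C_0)$. By (b), the process stops after $O(\log\log v)$ rounds. At that point we have fixed $O(\log v\log\log v)$ vertices, and $\log|G|=O(\log v\log\log v)$.

Finally, choose $\lceil\log|G|\rceil+1$ further vertices independently at random. Each non-identity element of $G$ fixes all of them with probability at most $1/(2|G|)$. So some choice completes a base. This proves (c). ∎

Two questions remain. We do not know whether the factor $\log\log v$ in (c) can be removed, or whether (b) can be proved without the classification of finite simple groups.
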